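\documentclass[12pt]{amsart}
\usepackage{amsmath, amsfonts, amssymb}
\usepackage[height=22.5cm, width=16cm]{geometry}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rank}{rank}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Zss}{Z^{\mathrm{ss}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
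\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\numberwithin{equation}{section}

\title{Quantization commutes with reduction for real forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a real reductive group act on a polarized projective manifold. We
prove that the equivariant cohomology of the polarizing bundle with
coefficients in a tempered representation is not changed by
restriction to the set of semistable points. Above an explicit power
of the bundle the same holds for all unitary representations. This
contains Teleman's quantization theorem, and it extends Schmid's
realization of the discrete series and the Eichler--Shimura
isomorphism to non-homogeneous manifolds.
\end{abstract}

\maketitle

\section{Introduction}

Let $U$ be a connected compact Lie group and let $G$ be a connected
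closed subgroup of $U^\C$ which is compatible with the Cartan
decomposition. Thus $G=K\exp\fp$ with $K:=G\cap U$ and
$\fp:=\fg\cap i\fu$. The main examples are the real forms of $U^\C$.
We fix a $U$-invariant inner product on $\fu\cong i\fu$. It makes
$X:=G/K$ a symmetric space of non-positive curvature. By $\rho$ we
denote half the sum of the positive restricted roots of $G$, counted
with multiplicities.

Let $Z$ be a connected compact complex manifold of dimension $n$.
Suppose that $U^\C$ acts holomorphically on $Z$ and on a line bundle
$L$ over $Z$, and that $L$ carries a $U$-invariant Hermitian metric of
positive curvature. The $\fp$-component $\mu_\fp\colon Z\to\fp$ of the
momentum map is given by
\[
\langle\mu_\fp(z),\xi\rangle
=\left.\frac{d}{dt}\right|_0\log|\exp(t\xi)\cdot\hat z|,
\qquad \hat z\in L^{-1}_z\setminus\{0\},\quad \xi\in\fp .
\]
With $\cM_\fp:=\mu_\fp^{-1}(0)$, the \emph{set of semistable points}
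of Heinzner and Schwarz \cite{HSch07} is
\[
\Zss:=\mathcal S_G(\cM_\fp)
=\{z\in Z;\ \overline{G\cdot z}\cap\cM_\fp\ne\emptyset\}.
\]
Heinzner and St\"otzel proved that it is open (\cite{HSt07},
Theorem~1.1). We exclude the trivial case $\Zss=Z$. Openness implies
\[
\gamma:=\min\{|\mu_\fp(z)|;\ z\in Z\setminus\Zss\}>0 .
\]

For $G=U^\C$ the principle that quantization commutes with reduction
says that the restriction $H^q(Z,L)^U\to H^q(\Zss,L)^U$ is bijective.
It is due to Guillemin and Sternberg \cite{GS82} for $q=0$ and to
Teleman \cite{Te00} for all $q$, see also \cite{Br01,Zh99}. For a real
form the set $\Zss$ is in general not Zariski open and its quotient is
not a complex space. We show that the principle remains true if
invariants are replaced by equivariant cohomology with unitary
coefficients.

Let $\pi$ be a unitary representation of $G$ on $\cH$, not necessarily
irreducible, and let $\cH^\infty$ be the Fr\'echet space of its smooth
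vectors. It is called \emph{tempered} if it is weakly contained in
$L^2(G)$. For a $G$-stable open subset $W$ of $Z$ we denote by
$H^*_G(W,L^k\otimes\pi)$ the total cohomology of the double complex
\[
C^*\bigl(\fg,K;\ \cE^{0,*}(W,L^k\otimes\cH^\infty)\bigr)
\]
of relative Lie algebra cochains with values in the Dolbeault complex.
For the borderline cases we use the following condition, whose second
half holds for every semisimple $G$.
\begin{itemize}
\item[(A)] $\Zss\neq\emptyset$, and $G$ is the identity component of a
real algebraic subgroup of $U^\C$.
\end{itemize}

\begin{theorem}\label{main}
The restriction map
\[
H^r_G(Z,L^k\otimes\pi)\longrightarrow H^r_G(\Zss,L^k\otimes\pi)
\]
is bijective for all $r$ in each of the following cases:
\begin{enumerate}
\item $\pi$ is tempered and $k\ge1$,
\item $\pi$ is any unitary representation and $k\gamma>|\rho|$.
\end{enumerate}
If \textup{(A)} holds, then $k=0$ is allowed in \textup{(1)} and
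$k\gamma=|\rho|$ is allowed in \textup{(2)}.
\end{theorem}

No assumption is made on the isotropy groups. For $G=U^\C$ part (1)
implies the theorem of Teleman quoted above. In section~\ref{examples}
we give an action of $\mathrm{SL}_2(\C)$, viewed as a real form, for
which the theorem covers all $k\ge2$ and the conclusion fails for $k=1$
and trivial $\pi$. So temperedness cannot be omitted in (1).

Taking $\pi=L^2(G)$ we obtain the unreduced $L^2$-Dolbeault cohomology
of $\Zss$ with respect to $G$-invariant metrics. For an irreducible
finite dimensional $G$-module $E$ let $\Pi(E)$ be the direct sum of
the discrete series representations with the infinitesimal character
of $E$.

\begin{theorem}\label{discreteseries}
Let $0$ be a regular value of $\mu_\fp$. Let $k\ge1$, or let $k\geq0$
and assume \textup{(A)}. Then there are isomorphisms of topological
$G$-modules
\[
H^r_{(2)}(\Zss,L^k)\cong\bigoplus_{p+q=r}H^p_{(2)}\bigl(X,H^q(Z,L^k)\bigr).
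\]
If $G$ is semisimple, $\rank G=\rank K$ and $\dim X=2m$, then for all
$q\in\mathbb Z$
\[
H^{m+q}_{(2)}(\Zss,L^k)\cong
\bigoplus_E\Hom_G\bigl(E,H^q(Z,L^k)\bigr)\otimes\Pi(E).
\]
\end{theorem}

If $Z$ is the full flag manifold, then $\Zss$ is the union of the open
$G$-orbits, and the last formula is Schmid's theorem \cite{Sch76}
summed over these orbits. Taking $\pi=L^2(G/\Gamma)$ we obtain the
following result, which for $Z=\PP^1$ and $G=\mathrm{SL}_2(\R)$ is the
Eichler--Shimura isomorphism.

\begin{theorem}\label{lattices}
Let $\Gamma$ be a discrete subgroup of $G$. Let $k\gamma>|\rho|$, or
let $k\gamma\ge|\rho|$ and assume \textup{(A)}.
\begin{enumerate}
\item If $\Gamma$ is cocompact, then the equivariant sheaf cohomology
of $\Zss$ is given by
\[
H^r_\Gamma(\Zss,L^k)\cong\bigoplus_{p+q=r}H^p\bigl(\Gamma,H^q(Z,L^k)\bigr).
\]
If moreover $0$ is a regular value of $\mu_\fp$, then the left hand
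side is the cohomology of $L^k$ on the compact complex orbifold
$\Gamma\backslash\Zss$.
\item If $\Gamma$ is arbitrary and $0$ is a regular value of
$\mu_\fp$, then
\[
H^r_{(2)}(\Gamma\backslash\Zss,L^k)\cong
\bigoplus_{p+q=r}H^p_{(2)}\bigl(\Gamma\backslash X,H^q(Z,L^k)\bigr).
\]
\end{enumerate}
\end{theorem}

If $\Zss$ is empty, then (1) is a vanishing theorem which is known from
the work of Borel and Wallach \cite{BW00} and of Bismut, Ma and Zhang
\cite{BMZ17}. For compact quotients of domains in flag manifolds, Dumas
and Sanders \cite{DS20} compare sheaf cohomology and group cohomology
in a range of low degrees which depends on the Hausdorff dimension of
the limit set. The quantization theorems for non-compact groups in
\cite{Ho09,Pa15} concern a different situation, where $G$ acts properly
and preserves the symplectic form.

\section{Outline of the proof}

The group $H^*_G(W,L^k\otimes\pi)$ is computed by $G$-invariant
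$\cH$-valued forms on $X\times W$. For every $z\in Z$ the Kempf--Ness
function $gK\mapsto\log|g^{-1}\hat z|$ is convex on $X$. The negative
gradient flows of these functions form an equivariant flow $\Phi_t$ on
$X\times Z$. It acts on our complex and is homotopic to the identity.
Let $Z_c:=\{z\in Z;\ |\mu_\fp(z)|<c\}$, so that $Z_\gamma\subset\Zss$.
Over $\Zss$ the speed of the flow tends to zero, and this shows that
$\Zss$ and $Z_\gamma$ have the same cohomology.

It remains to compare $Z$ and $Z_\gamma$. Let $u$ be a cocycle on $Z_b$
which vanishes on $Z_a$, where $a<b$. We have to show that
$\Phi_t^*u$ tends to zero. The metric of $L^k$ contributes a factor
$e^{-ka^2t}$. However, the differential of $\Phi_t$ grows exponentially
at a rate which does not depend on $k$, so a pointwise estimate works
only for large $k$. We therefore take the limit in the sense of
currents, as Harvey and Lawson do in Morse theory \cite{HL01}.

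The distortion of forms under $\Phi_t$ is bounded by the square root of
the volume form of a sum of translates of the K\"ahlerian form. As in
Gromov's bound for the entropy of holomorphic maps \cite{Gr03}, the
integral of such a volume form is determined by cohomology. The
translates which occur depend on the flow line. But if $b-a$ is small,
then the flow lines are nearly geodesic, and the lines with a given end
point involve only few translates. Summation over the end points leads
to the $L^2$-norm of the matrix coefficients of $\pi$ on a ball of
radius $bt$. Up to polynomial factors this norm is bounded if $\pi$ is
tempered and is at most $e^{|\rho|bt}$ in general. This accounts for
the two cases of Theorem~\ref{main}. No stratification of the unstable
set is needed.

\section{The equivariant Dolbeault complex}\label{complex}

We fix $\pi$ and $k\ge0$ and set $o:=eK\in X$. On $X\times Z$ we have
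the diagonal $G$-action and the involutive bundle
$\cV:=T^\C X\oplus T^{0,1}Z$. The sections of $\Lambda\cV^*$ are the
complex differential forms modulo the ideal generated by the
$(1,0)$-forms on $Z$. Exterior differentiation induces the operator
$D=d_X+\bar\partial$ on the smooth sections of
$\Lambda\cV^*\otimes L^k\otimes\cH$. A smooth map between open subsets
of $X\times Z$ is called \emph{fibered} if it commutes with the
projection onto $Z$. Such a map preserves the ideal and lifts trivially
to $L$. Hence pulling back by fibered maps commutes with $D$, and the
usual homotopy formula holds for smooth families of fibered maps.

For a $K$-stable open subset $W$ of $Z$ let $\cA(W)$ be the complex of
$G$-invariant smooth sections of $\Lambda\cV^*\otimes L^k\otimes\cH$ on
\[
\widetilde W:=\{(gK,z);\ g^{-1}z\in W\}\cong G\times_KW .
\]
Note that $\widetilde W=X\times W$ if $W$ is $G$-stable. Let
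$F:=\Lambda\fp^*\otimes\Lambda^{0,*}T^*Z\otimes L^k$. Restriction to
$\{o\}\times W$ gives the usual description of invariant forms by
cochains (cf.\ \cite{BW00}, VII.2):
\begin{equation}\label{cochains}
\cA(W)=C^\infty(W,F\otimes\cH^\infty)^K,\qquad
D=\bar\partial+\sum_j\varepsilon_j\bigl(\pi(e_j)+\cL_{e_j}\bigr).
\end{equation}
Here $(e_j)$ is an orthonormal basis of $\fp$, the $\varepsilon_j$ are
the exterior multiplications by the dual basis, and
$\cL_\xi:=\frac{d}{dt}|_0(\exp t\xi)_*$ is the action of
$\xi\in\fu^\C$ on $\cE^{0,*}(W,L^k)$. Tensor products are graded, so
the $\varepsilon_j$ anticommute with odd operators on $\cE^{0,*}$. Thus
$\cA(W)$ is the complex which defines $H^*_G(W,L^k\otimes\pi)$.

Let $\omega$ be the K\"ahlerian form on $Z$ with potential
$\log|\hat z|$, normalized such that
$\grad\langle\mu_\fp,\xi\rangle$ is the vector field $\xi_Z$ induced by
$\xi\in\fp$. A \emph{current} on $W$ is a continuous linear map
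$w\colon C_c^\infty(W,F^*)\to\cH^\infty$. A smooth section $u$ of
$F\otimes\cH^\infty$ defines the current
$\psi\mapsto\int\psi(u)\,\omega^n$. The $K$-invariant currents form a
complex $\cA'(W)$ with the differential \eqref{cochains}.

\begin{lemma}\label{regularization}
The inclusion $\cA(W)\to\cA'(W)$ induces an isomorphism in cohomology.
\end{lemma}

\begin{proof}
Both are bounded double complexes, so it suffices to prove this for the
differential $\bar\partial$. By averaging over $K$ we may also drop the
invariance condition. The sheaves of smooth sections and of currents
are modules over the smooth functions. Hence it is enough to show that
their quotient is an exact complex of sheaves.

Let $w$ be a current near $0\in\C^n$ such that $\bar\partial w$ is
smooth, and let $\chi$ be a cut-off function which equals $1$ near $0$.
The Bochner--Martinelli convolution operator $B$ satisfies
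$\chi w=\bar\partial B(\chi w)+B\bar\partial(\chi w)$. This follows by
transposition from the formula for scalar test forms and therefore
holds for vector valued currents. The kernel of $B$ is smooth off the
diagonal, so the last term is smooth near $0$.
\end{proof}

The action of $\fg$ on forms is not the complexification of the action
of $\fu$. The difference can be removed by a conjugation of the kind
used in equivariant de Rham theory \cite{Ka93}. Write $e_j=i\xi_j$ with
$\xi_j\in\fu$ and set
\[
D':=\bar\partial+\sum_j\varepsilon_j\bigl(\pi(e_j)+i\cL_{\xi_j}\bigr).
\]

\begin{lemma}\label{conjugation}
There is a $K$-invariant nilpotent endomorphism $N$ of the bundle $F$
such that $D=e^{2N}D'e^{-2N}$.
\end{lemma}

\begin{proof}
Let $\iota_\xi$ be the contraction with $-\xi_Z^{0,1}$. Set
$\cL''_\xi:=\bar\partial\iota_\xi+\iota_\xi\bar\partial$ and
$\cL'_\xi:=\cL_\xi-\cL''_\xi$. In holomorphic coordinates and frames
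$\cL'_\xi$ acts on the coefficients of a form as a holomorphic
differential operator. Hence it commutes with all $\iota_\zeta$.
Moreover $\cL'_\xi$ is complex linear and $\cL''_\xi$ is antilinear in
$\xi$. With
\[
D_0:=\bar\partial+\sum\varepsilon_j(\pi(e_j)+\cL'_{e_j}),\qquad
S:=\sum\varepsilon_j\cL''_{e_j},\qquad
N:=\sum\varepsilon_j\iota_{e_j}
\]
we therefore have $D=D_0+S$, $D'=D_0-S$ and $[N,D_0]=S$. Since
$[\iota_\xi,\cL''_\zeta]$ is a contraction, $[N,[N,S]]=0$. Consequently
\[
e^{2N}D'e^{-2N}=\bigl(D_0+2S+2[N,S]\bigr)-\bigl(S+2[N,S]\bigr)=D.
\qedhere
\]
\end{proof}

\begin{proposition}\label{global}
$\displaystyle H^r_G(Z,L^k\otimes\pi)\cong\bigoplus_{p+q=r}
H^p\bigl(\fg,K;\cH^\infty\otimes H^q(Z,L^k)\bigr)$.
\end{proposition}

\begin{proof}
Hodge theory gives a continuous $U$-equivariant operator $h$ on
$\cE^{0,*}(Z,L^k)$ such that $1-\bar\partial h-h\bar\partial$ is the
projection onto the harmonic forms. It extends to the completed tensor
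product with $\cH^\infty$, and
$D'h+hD'=\bar\partial h+h\bar\partial$. Hence $(\cA(Z),D')$ is
homotopy equivalent to its subcomplex of cochains with harmonic values.
The action of $U^\C$ on $H^q(Z,L^k)$ is holomorphic, so $e_j$ acts
there as $i\cL_{\xi_j}$. The subcomplex is therefore the sum of the
complexes $C^*(\fg,K;\cH^\infty\otimes H^q(Z,L^k))$, shifted by $q$.
\end{proof}

\section{The gradient flow}\label{flow}

For $x=gK$ let $\omega_x:=(g^{-1})^*\omega$, and let $|\cdot|_x$ denote
the norms on $TZ$ and on $L$ obtained by translating the given ones by
$g$. Together with the metric of $X$ they define $G$-invariant metrics
on $\cV$ and $L$ over $X\times Z$. The Kempf--Ness function is
\[
\varphi(gK,z):=\log|g^{-1}\hat z|-\log|\hat z| .
\]
For $\ell\in L_z$ we have
\begin{equation}\label{metric}
|\ell|_o=e^{\varphi(x,z)}\,|\ell|_x .
\end{equation}
For $\xi\in\fp$ the function
$\tau\mapsto\log|\exp(-\tau\xi)g^{-1}\hat z|$ is subharmonic on $\C$
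and does not depend on the imaginary part of $\tau$. Hence
$\varphi(\cdot,z)$ is convex on $X$. Its negative gradient is
\[
V(gK,z)=g_*\mu_\fp(g^{-1}z),
\]
where $\fp$ is identified with $T_oX$. Let $\eta:=|V|$. The vector
field $V$ on $X\times Z$ is bounded and $G$-invariant. Its flow
$\Phi_t(x,z)=(x_t,z)$ exists for all $t$ and consists of
$G$-equivariant fibered maps. The first lemma is standard for convex
functions, see e.g.\ \cite{KLM09}.

\begin{lemma}\label{speed}
The function $t\mapsto\eta(x_t,z)$ is non-increasing and
\begin{equation}\label{drop}
\varphi(x,z)-\varphi(x_t,z)=\int_0^t\eta(x_s,z)^2\,ds .
\end{equation}
If $z\in\Zss$, then $\eta(x_t,z)\to0$ for $t\to\infty$.
\end{lemma}

\begin{proof}
We omit $z$ from the notation. The first assertions follow from
$\frac{d}{dt}\varphi(x_t)=-\eta^2$ and
$\frac{d}{dt}\eta^2=-2\Hess\varphi(V,V)\le0$. Let $\eta_\infty$ be the
limit of $\eta(x_t)$. For $y\in X$ convexity gives
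\[
\varphi(y)-\varphi(x_t)\le\eta(y)\,d(y,x_t)
\le\eta(y)\Bigl(d(y,x)+\int_0^t\eta(x_s)\,ds\Bigr).
\]
Dividing by $t$ we get $\eta_\infty^2\le\eta(y)\eta_\infty$. If $z$ is
semistable, then $\inf_y\eta(y)=0$.
\end{proof}

\begin{lemma}\label{straight}
Let $0<a<b$ and $\delta:=\frac12\sqrt{b^2-a^2}$. If $\eta(x,z)\le b$
and $\eta(x_t,z)\ge a$, then every $x_s$ with $0\le s\le t$ has
distance at most $\delta t$ from the geodesic segment $[x,x_t]$.
\end{lemma}

\begin{proof}
Let $l\le bt$ be the length of the curve $(x_s)_{0\le s\le t}$ and let
$d:=d(x,x_t)$. By \eqref{drop} and convexity,
$al\le\varphi(x,z)-\varphi(x_t,z)\le bd$. Consider the Euclidean
comparison triangle of $x,x_t,x_s$. Its third vertex lies in the solid
ellipse with major axis $l$ whose foci are the first two vertices. Its
distance from the segment between the foci is at most the semi-minor
axis $\frac12\sqrt{l^2-d^2}\le\delta t$. Since $X$ is a
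$\mathrm{CAT}(0)$ space, the same bound holds in $X$.
\end{proof}

From now on $x_t=x_t(z)$ denotes the flow line which starts at $o$. The
differential of $\Phi_t$ defines a linear map
$T\colon\cV_{(o,z)}\to\cV_{(x_t,z)}$. Let $J_t(z)$ be the norm of the
map which $T$ induces on the exterior algebra.

\begin{lemma}\label{distortion}
There is a constant $C$ such that for all $t\ge0$ and $z\in Z$ the
inequality
\[
J_t(z)^2\,\omega^n\le
C\Bigl(\omega+\omega_{x_t}+t\int_0^t\omega_{x_s}\,ds\Bigr)^n
\]
holds at the point $z$.
\end{lemma}

\begin{proof}
For $\xi\in T_oX$ and $w\in T_zZ$ write $d\Phi_s(\xi,w)=(Y_s,w)$. Then
$\nabla_sY_s=-\Hess\varphi(Y_s)+\partial_wV$, where $\partial_wV$ is
the derivative of $V(x_s,\cdot)\colon Z\to T_{x_s}X$. The formula for
$V$ shows $|\partial_wV|\le C_0|w|_{x_s}$ with
$C_0:=\max|d\mu_\fp|$. The Hessian is non-negative, so
\[
|Y_t|\le|\xi|+C_0\int_0^t|w|_{x_s}\,ds .
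\]
It follows that
\[
|(\xi,w)|^2+|d\Phi_t(\xi,w)|^2\le
3|\xi|^2+|w|_o^2+|w|_{x_t}^2+2C_0^2\,t\int_0^t|w|^2_{x_s}\,ds .
\]
This inequality of quadratic forms persists for their Hermitian
extensions. We restrict these to $\cV$ and compare determinants. This
gives the asserted bound with $\det(1+T^*T)$ in place of $J_t(z)^2$.
Finally $J_t(z)$ is a product of some of the singular values
$\lambda_j$ of $T$, and hence
$J_t(z)^2\le\prod(1+\lambda_j^2)=\det(1+T^*T)$.
\end{proof}

\section{The mean distortion of the flow}\label{mean}

If $\pi$ is tempered, let $\theta:=0$ and let $\Xi_\pi$ be
Harish-Chandra's spherical function $\Xi$. Otherwise let $\theta:=1$
and $\Xi_\pi:=1$. We view $\Xi_\pi$ also as a function on $X$. Let
$\Delta_K:=-\sum f_j^2$ for an orthonormal basis $(f_j)$ of $\fk$. We
need three facts from harmonic analysis.

First, there are $C>0$ and $\nu\in\mathbb N$ such that
\begin{equation}\label{coefficients}
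|\langle\pi(g)v,v'\rangle|\le C\,\Xi_\pi(g)\,\|v\|_K\|v'\|_K,
\qquad \|v\|_K:=\|\pi(1+\Delta_K)^\nu v\|,
\end{equation}
for all $g\in G$ and all $K$-smooth vectors $v,v'$. This is trivial for
$\theta=1$. For $\theta=0$ it is the theorem of Cowling, Haagerup and
Howe \cite{CHH88} summed over the $K$-types, see also \cite{Su09}. The
reductive case follows from the semisimple one by restriction to the
commutator group, since the center acts unitarily. Second,
$\Xi_\pi(x)\le C\,\Xi_\pi(y)$ whenever $d(x,y)\le1$. Third, for the
ball $X_R$ of radius $R$ around $o$ we have
\begin{equation}\label{growth}
\vol X_R\le C(1+R)^Ce^{2|\rho|R},\qquad
\int_{X_R}\Xi_\pi^2\le C(1+R)^Ce^{2\theta|\rho|R}.
\end{equation}
Indeed, for $H$ in the positive chamber the volume density in polar
coordinates is at most $Ce^{2\rho(H)}$, and
$\Xi(\exp H)\le C(1+|H|)^Ce^{-\rho(H)}$. For these properties of $\Xi$
see \cite{GV88}, section~4.6.

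We write $f\lesssim f'$ if $f\le C(1+t)^Cf'$ for all $t\ge0$, with a
constant which does not depend on the points of $X$ and $Z$ involved.
Fix $0<a<b$, let $\delta$ be as in Lemma~\ref{straight} and set
\[
B_t:=\{z\in Z;\ \eta(o,z)\le b\text{ and }\eta(x_t(z),z)\ge a\}.
\]
Lemma~\ref{speed} gives
\begin{equation}\label{onB}
d(o,x_t(z))\le bt\quad\text{and}\quad
\varphi(x_t(z),z)\le-a^2t\qquad\text{for }z\in B_t .
\end{equation}
Volumes in $Z$ are taken with respect to $\omega^n$. The following
estimate is the main step of the proof.

\begin{proposition}\label{key}
$\displaystyle\int_{B_t}\Xi_\pi(x_t(z))\,J_t(z)\,\omega^n\lesssim
e^{(\theta b+n\delta)|\rho|t}\,\vol(B_t)^{1/2}$.
\end{proposition}

\begin{proof}
Let $\cN$ be a maximal subset of $X$ whose points have mutual distances
at least $1$. The balls of radius $1$ around its points cover $X$, and
the open balls of radius $\frac12$ are disjoint. Let $\cN_t$ be the set
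of $y\in\cN$ with $d(o,y)\le bt+1$. By \eqref{growth},
\begin{equation}\label{sum}
\sum_{y\in\cN_t}\Xi_\pi(y)^2\lesssim e^{2\theta b|\rho|t}.
\end{equation}
We divide $B_t$ into disjoint Borel sets $B(y)$, $y\in\cN_t$, such that
$d(x_t(z),y)\le1$ for $z\in B(y)$.

Let $P(y)$ be the set of points of $\cN$ at distance at most
$\delta t+2$ from $[o,y]$. It is covered by at most $bt+2$ balls of
radius $\delta t+3$, so $\#P(y)\lesssim e^{2\delta|\rho|t}$. Consider
the K\"ahlerian form
\[
\hat\omega_y:=\sum_{y'\in P(y)}\omega_{y'} .
\]
Let $z\in B(y)$. The segment $[o,x_t(z)]$ lies within distance $1$ of
$[o,y]$. By Lemma~\ref{straight} every $x_s(z)$ with $0\le s\le t$
therefore lies within distance $1$ of a point of $P(y)$. Equivariance
and compactness of $Z$ give $\omega_x\le C\omega_{x'}$ for
$d(x,x')\le1$. Hence $\omega_{x_s(z)}\le C\hat\omega_y$ for
$0\le s\le t$, and Lemma~\ref{distortion} yields
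$J_t^2\,\omega^n\lesssim\hat\omega_y^n$ on $B(y)$.

Since $G$ is connected, $\hat\omega_y$ is cohomologous to
$\#P(y)\,\omega$. Thus
\[
\int_{B(y)}J_t^2\,\omega^n\lesssim\int_Z\hat\omega_y^n
=(\#P(y))^n\int_Z\omega^n\lesssim e^{2n\delta|\rho|t}.
\]
We apply the Cauchy--Schwarz inequality first on each $B(y)$ and then
to the sum over $y$:
\begin{align*}
\int_{B_t}\Xi_\pi(x_t)\,J_t\,\omega^n
&\lesssim e^{n\delta|\rho|t}\sum_{y\in\cN_t}\Xi_\pi(y)\vol(B(y))^{1/2}\\
&\le e^{n\delta|\rho|t}
\Bigl(\sum_{y\in\cN_t}\Xi_\pi(y)^2\Bigr)^{1/2}\vol(B_t)^{1/2}.
\end{align*}
Now use \eqref{sum}.
\end{proof}

The next lemma is needed only for the borderline cases.

\begin{lemma}\label{small}
If \textup{(A)} holds, then there is an $\alpha>0$, independent of $a$
and $b$, such that $\vol(B_t)\le Ce^{-2\alpha a^2t}$.
\end{lemma}

\begin{proof}
Let $L^l$ be very ample and $E:=H^0(Z,L^l)^*$. Evaluation on $\hat z^l$
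defines an equivariant map $j\colon L^{-1}\to E$ such that
$\|j(\hat z)\|$ is comparable to $|\hat z|^l$. Let $z_0\in\cM_\fp$. By
convexity $\varphi(\cdot,z_0)\ge0$, so $0$ is not in the closure of
$G\cdot j(\hat z_0)$.

We regard $E$ as a real vector space. If all homogeneous invariant
polynomials of positive degree vanish at a vector of $E$, then by the
real Hilbert--Mumford criterion (\cite{Bi71}, Theorem~5.2) a one
parameter subgroup of $G$ drives this vector to $0$. Here we use that
$G$ is the identity component of an algebraic group. Hence there is a
real invariant polynomial $P$ of some degree $d>0$, homogeneous and with
$P(j(\hat z_0))\ne0$. The function
\[
f(z):=\|j(\hat z)\|^{-2d}\int_0^{2\pi}P\bigl(e^{i\tau}j(\hat z)\bigr)^2\,d\tau
\]
is well defined and real analytic on $Z$, and $f(z_0)>0$. Invariance of
$P$ gives $f(z)\le Ce^{2dl\varphi(x,z)}$ for all $x\in X$. By
\eqref{onB} we get $f\le Ce^{-2dla^2t}$ on $B_t$.

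Since $Z$ is connected, the Weierstrass preparation theorem shows that
$f$ is locally a unit times a monic polynomial in one real coordinate.
Hence $f^{-\beta}$ is integrable on $Z$ for some $\beta>0$. The lemma
follows with $\alpha:=\beta dl$.
\end{proof}

\section{The restriction map is bijective}\label{restriction}

Let $W$ be either $Z$ or $\Zss$, and set
$W_c:=\{z\in W;\ |\mu_\fp(z)|<c\}$. Then $\widetilde{W}_c$ is the
subset of $X\times W$ where $\eta<c$, and it is mapped into itself by
$\Phi_t$ for $t\ge0$. We call an interval $[a,b]$ with $0<a<b$
\emph{negligible} for $W$ if every cocycle in $\cA(W_b)$ which vanishes
on $W_a$ is of the form $Dw$, where $w\in\cA'(W_b)$ vanishes on $W_a$.

\begin{lemma}\label{negligible}
If all subintervals of $[a,b]$ are negligible for $W$, then the
restriction $\cA(W_b)\to\cA(W_c)$ induces an isomorphism in cohomology
for $a<c<b$.
\end{lemma}

\begin{proof}
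First let $a<c<c'\le b$, and let $u\in\cA(W_{c'})$ be a cocycle with
$u=Dv$ on $W_c$. Choose a $K$-invariant smooth function $\chi$ with
support in $Z_c$ which equals $1$ on $Z_a$. Then $u-D(\chi v)$ vanishes
on $W_a$. So $u$ is exact in $\cA'(W_{c'})$, and by
Lemma~\ref{regularization} in $\cA(W_{c'})$. Thus restriction from
$W_{c'}$ to $W_c$ is injective in cohomology.

Now let $u\in\cA(W_c)$ be a cocycle. Choose $c_0\in(a,c)$ and a
function $\chi$ as above which equals $1$ on $Z_{c_0}$. The cocycle
$D(\chi u)\in\cA(W_b)$ vanishes on $W_{c_0}$. Hence it equals $Dw$ for
a current $w$ which vanishes on $W_{c_0}$. By
Lemma~\ref{regularization} the cocycle $\chi u-w$ defines a cohomology
class of $\cA(W_b)$. This class agrees with that of $u$ on $W_{c_0}$,
and by the first step also on $W_c$.
\end{proof}

Let $u\in\cA(W_b)$ be a cocycle which vanishes on $W_a$. For $t\ge0$
the same is true of $u_t:=\Phi_t^*u$, and the homotopy formula reads
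\begin{equation}\label{homotopy}
u=u_t-D\int_0^t\iota_Vu_s\,ds .
\end{equation}
In the description \eqref{cochains}, $\iota_V$ is the endomorphism of
$F$ given by contraction with $\mu_\fp$.

\begin{lemma}\label{semistable}
Every interval $[a,b]$ with $0<a<b$ is negligible for $\Zss$.
\end{lemma}

\begin{proof}
By Lemma~\ref{speed} the open sets $\{z\in\Zss;\ \eta(x_t(z),z)<a\}$
increase with $t$ and exhaust $\Zss$. Hence $u_t$ vanishes on any given
compact subset of $\Zss_b$ for large $t$, and we can let $t\to\infty$
in \eqref{homotopy}.
\end{proof}

If (A) holds, let $k':=k+\alpha$ with $\alpha$ as in Lemma~\ref{small}.
Otherwise let $k':=k$.

\begin{proposition}\label{unstable}
The interval $[a,b]$ is negligible for $Z$ if
\[
\epsilon(a,b):=k'a^2-\Bigl(\theta b+\frac n2\sqrt{b^2-a^2}\Bigr)|\rho|>0 .
\]
\end{proposition}

\begin{proof}
Let $\epsilon:=\epsilon(a,b)$, and let $u$ be any element of $\cA(Z_b)$
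which vanishes on $Z_a$. Fix $b'<b$ and let
$Q:=\{z\in Z;\ |\mu_\fp(z)|\le b'\}$. We claim that
\begin{equation}\label{decay}
\|u_t(\psi)\|\lesssim e^{-\epsilon t}\,\|\psi\|_{C^{2\nu}}
\end{equation}
for all test sections $\psi$ with support in $Q$. The constant may
depend on $u$ and $b'$.

Let $v\in\cH$ be a unit vector, and let $\psi^\sharp$ be the section of
$F$ which corresponds to $\psi$ under the Hermitian metric. Since $u_t$
is $K$-invariant,
\[
\langle u_t(\psi),v\rangle=\int_Q\langle u_t,\Psi\rangle\,\omega^n,
\qquad\text{where }\Psi:=\int_K(h\cdot\psi^\sharp)\otimes\pi(h)v\,dh .
\]
Applying $\pi(h_0)$, $h_0\in K$, to the values of $\Psi$ has the same
effect as applying $h_0^{-1}$ to the first factor in the integral.
Hence these values are $K$-smooth and
$\|\Psi(z)\|_K\le C\|\psi\|_{C^{2\nu}}$.

Let $z\in Q$ and $x_t(z)=gK$. Then $g^{-1}z\in Q$ by Lemma~\ref{speed},
and $u_t(z)=0$ unless $z\in B_t$. Since $u$ is $G$-invariant,
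\[
u_t(z)=\bigl(R\otimes\pi(g)\bigr)\,u(g^{-1}z).
\]
Here $R\colon F_{g^{-1}z}\to F_z$ is the isometry $g_*$ onto the fiber
of $\Lambda\cV^*\otimes L^k$ at $(x_t,z)$ followed by $\Phi_t^*$. By
\eqref{metric} and \eqref{onB} its norm is at most $e^{-ka^2t}J_t(z)$
for $z\in B_t$. The function $\|u\|_K$ is bounded on $Q$. Therefore
\eqref{coefficients} gives
\[
|\langle u_t(\psi),v\rangle|\le C\,\|\psi\|_{C^{2\nu}}\,e^{-ka^2t}
\int_{B_t}\Xi_\pi(x_t)\,J_t\,\omega^n .
\]
Proposition~\ref{key}, together with Lemma~\ref{small} if (A) holds,
now proves \eqref{decay}.

Next we pass from the norm of $\cH$ to the topology of $\cH^\infty$.
Let $\Omega:=\sum e_j^2+\Delta_K$ be the Casimir element. Then
$2\Delta_K-\Omega=-\sum e_j^2-\sum f_j^2$, so the topology of
$\cH^\infty$ is defined by the seminorms
$\|\pi(\Delta_K^p\Omega^q)v\|$, $p,q\ge0$ (\cite{Ne59}). The operator
$\pi(\Omega)$ commutes with $G$. Hence $\pi(\Omega^q)u$ is again an
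element of $\cA(Z_b)$ which vanishes on $Z_a$. Using $K$-invariance we
get
\[
\pi(\Delta_K^p\Omega^q)\,u_t(\psi)=\bigl(\pi(\Omega^q)u\bigr)_t(\Delta_K^p\psi).
\]
By \eqref{decay} the norm of this vector is
$\lesssim e^{-\epsilon t}\|\psi\|_{C^{2\nu+2p}}$.

It follows that $u_t(\psi)\to0$ in $\cH^\infty$ for every test section
$\psi$ on $Z_b$, and that $w:=-\int_0^\infty\iota_Vu_s\,ds$ defines an
element of $\cA'(Z_b)$. It vanishes on $Z_a$. If $u$ is a cocycle, then
\eqref{homotopy} gives $u=Dw$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
In each of the cases listed in the theorem we have
$k'\gamma>\theta|\rho|$. Choose $a_0\in(0,\gamma)$ with
$k'a_0>\theta|\rho|$, and choose $b_0>\max|\mu_\fp|$. Then
$\epsilon(a,a)>0$ on $[a_0,b_0]$. By uniform continuity
$\epsilon(a,b)>0$ for all sufficiently short subintervals $[a,b]$ of
$[a_0,b_0]$. Applying Proposition~\ref{unstable} and
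Lemma~\ref{negligible} finitely many times, we see that the composition
\[
\cA(Z)\longrightarrow\cA(\Zss)\longrightarrow\cA(Z_\gamma)
\]
induces an isomorphism in cohomology. Since $Z_\gamma=\Zss_\gamma$, the
same holds for the second map by Lemmas~\ref{semistable} and
\ref{negligible}. Hence it holds for the first.
\end{proof}

\begin{remark}
Let $G=U^\C$. There is an irreducible tempered $\pi$ with
$H^*(\fg,K;\cH^\infty)\ne0$ (\cite{BW00}, III.5.1). Averaging the
factor $\cE^{0,*}(W,L^k)$ over $U$ commutes with $D'$ and with
restrictions. It splits off the tensor product of the finite
dimensional complex $C^*(\fg,K;\cH^\infty)$ and $\cE^{0,*}(W,L^k)^U$.
By the K\"unneth formula, Theorem~\ref{main} gives
$H^q(Z,L^k)^U\cong H^q(\Zss,L^k)^U$ for $k\ge1$, and for $k=0$ if
$\Zss\ne\emptyset$. This is the Dolbeault version of \cite{Te00},
Proposition~2.11(a).
\end{remark}

\section{Discrete series and discrete subgroups}\label{applications}

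Let $\Gamma$ be a discrete subgroup of $G$, and let $\pi$ be the left
regular representation on $\cH=L^2(G/\Gamma)$. Smooth vectors are
smooth functions. So a $G$-invariant smooth $\cH$-valued form $u$ can
be evaluated at $e\Gamma$. This gives a $\Gamma$-invariant smooth form
$u^\flat$. It determines $u$, since the value of $u$ at $g\Gamma$ is
$g_*u^\flat$.

\begin{lemma}\label{cocompact}
If $\Gamma$ is cocompact and $W$ is $G$-stable and open, then
$H^*_G(W,L^k\otimes\pi)$ is the equivariant sheaf cohomology
$H^*_\Gamma(W,L^k)$.
\end{lemma}

\begin{proof}
Since $G/\Gamma$ is compact, $u\mapsto u^\flat$ identifies $\cA(W)$
with the complex of all $\Gamma$-invariant smooth sections of
$\Lambda\cV^*\otimes L^k$ on $X\times W$. Consider the direct images on
$W$ of the sheaves of smooth sections. As $X$ is contractible, they
form a resolution of $\cO(L^k)$ by fine $\Gamma$-sheaves. Their modules
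of global sections have no higher group cohomology, because there is a
smooth function on $X$ whose $\Gamma$-translates form a locally finite
partition of unity. Hence the invariant sections compute
$H^*_\Gamma(W,L^k)$.
\end{proof}

\begin{lemma}\label{proper}
Let $0$ be a regular value of $\mu_\fp$. Then $G$ acts properly on
$\Zss$ with compact quotient. For every unitary representation, pulling
back by the projection is a homotopy equivalence
$\cE^{0,*}(\Zss,L^k\otimes\cH)^G\to\cA(\Zss)$.
\end{lemma}

\begin{proof}
For $z\in\cM_\fp$ the Hessian of $\varphi(\cdot,z)$ at $o$ is
$\xi\mapsto|\xi_Z(z)|^2$. It is positive definite, since
$\xi_Z=\grad\langle\mu_\fp,\xi\rangle$ and $0$ is a regular value. Thus
$\varphi(\cdot,z)$ has a critical point if and only if
$z\in G\cdot\cM_\fp$, and this point $\sigma(z)$ is unique and
non-degenerate. By the implicit function theorem $G\cdot\cM_\fp$ is
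open and $\sigma$ is smooth. Every semistable orbit meets this open
set, so $\Zss=G\cdot\cM_\fp$. The quotient is compact because $\cM_\fp$
is compact, and the action is proper because $\sigma\colon\Zss\to X$ is
equivariant. Moving $x$ along the geodesic to $\sigma(z)$ retracts
$X\times\Zss$ onto the graph of $\sigma$ through equivariant fibered
maps. The last assertion follows from the homotopy formula.
\end{proof}

We recall the relation to $L^2$-cohomology. Let $G$ act properly and
with compact quotient on a manifold $M$, and consider an equivariant
elliptic complex on $M$ with invariant metrics. The two cases we need
are the Dolbeault complex of $L^k$ on $\Zss$ and the de Rham complex of
$X$ with values in a finite dimensional $G$-module $E$. Let
$Q\subset M$ be a compact set such that the translates of its interior
cover $M$. For an invariant $\cH$-valued form $u$, the integral
\[
\int_Q\|\nabla^ju\|^2=\int_{G/\Gamma}\int_{g^{-1}Q}|\nabla^ju^\flat|^2
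\]
is comparable to the square of the $L^2$-norm of $\nabla^ju^\flat$ on
$\Gamma\backslash M$. By the Sobolev lemma, $u\mapsto u^\flat$
therefore identifies the invariant smooth $\cH$-valued forms with the
forms on $\Gamma\backslash M$ all of whose derivatives are square
integrable. Local elliptic estimates, integrated over $G/\Gamma$ in the
same way, and completeness of the metric show that these are the forms
in the domains of all powers of the Laplacian. This subcomplex computes
the unreduced $L^2$-cohomology (\cite{BL92}, Theorem~2.12). In the
situation of Lemma~\ref{proper} we obtain
\begin{equation}\label{L2}
\begin{split}
H^*_G(\Zss,L^k\otimes\pi)&=H^*_{(2)}(\Gamma\backslash\Zss,L^k),\\
H^*(\fg,K;\cH^\infty\otimes E)&=H^*_{(2)}(\Gamma\backslash X,E).
\end{split}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{discreteseries}]
For trivial $\Gamma$ the representation $\pi$ is tempered. The first
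formula follows from Theorem~\ref{main}, Proposition~\ref{global} and
\eqref{L2}. All isomorphisms involved are induced by continuous maps of
Fr\'echet complexes which commute with the right regular action of $G$.
They are homeomorphisms by the open mapping theorem.

If $G$ is semisimple, $\rank G=\rank K$ and $E$ is irreducible, then by
a theorem of Borel (\cite{Bo85}, Theorem~A) $H^p_{(2)}(X,E)$ vanishes
for $p\ne m$ and equals $\Pi(E)$ for $p=m$. This gives the second
formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lattices}]
For cocompact $\Gamma$ we have
$H^*(\fg,K;\cH^\infty\otimes E)=H^*(\Gamma,E)$ (\cite{BW00}, VII.2).
The formula in (1) therefore follows from Theorem~\ref{main},
Proposition~\ref{global} and Lemma~\ref{cocompact}. If $0$ is a regular
value, then $\Gamma$ acts properly and with compact quotient on $\Zss$
by Lemma~\ref{proper}. In this case equivariant cohomology is the
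cohomology of the sheaf of invariant sections on the quotient. For (2)
we use \eqref{L2} instead of Lemma~\ref{cocompact}.
\end{proof}

\begin{remark}
The formula in Theorem~\ref{lattices}(1) also holds for a projective
variety with rational singularities, with the metric induced by an
equivariant projective embedding. Indeed, pull $L$ back to an
equivariant projective resolution and let $\omega$ be any $U$-invariant
K\"ahlerian form on it. Sections~\ref{complex} to \ref{restriction} use
only that the curvature of $L$ is non-negative, that a power of $L$ is
globally generated and that $\Zss$ is open. These properties pass to
the resolution, and neither side of the formula changes.
\end{remark}

\section{Examples}\label{examples}

Let $G$ be a semisimple real form of $U^\C$ with $\rank G=\rank K$, and
let $Z_0$ be the full flag manifold with an ample bundle $L_0$. Then
$\cM_\fp$ consists of the points whose isotropy group in $U$ is a
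maximal torus of $K$. Hence $0$ is a regular value, and the semistable
set is the union of the open $G$-orbits (\cite{Wo69}). Regularity is
stable under small perturbations. So for an arbitrary pair $(Z,L)$,
Theorem~\ref{discreteseries} applies to $Z_0\times Z$ with the
polarization $L_0^j\boxtimes L$ as soon as $j$ is large.

For $G=\mathrm{SL}_2(\R)$, $Z=\PP^1$ and $L=\cO(1)$, the set $\Zss$ is
the union of the two half planes $\mathbb H^\pm$, and $\gamma=|\rho|$.
For cocompact $\Gamma$ and $k\ge1$ Theorem~\ref{lattices} gives
\[
H^1(\Gamma,S^k\C^2)\cong H^1(\Gamma\backslash\mathbb H^+,\cO(k))\oplus
H^1(\Gamma\backslash\mathbb H^-,\cO(k)).
\]
By Serre duality this is the Eichler--Shimura isomorphism in weight
$k+2$. For $k=0$ the restriction map is not surjective in degree $0$.

We end with an example where the restriction map fails to be surjective
for an ample bundle.

\begin{proposition}
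There is a threefold $Z$ with an action of $G\cong\mathrm{SL}_2(\C)$
such that \textup{(A)} holds, $2\gamma=|\rho|$, and
$H^1_G(Z,L)\to H^1_G(\Zss,L)$ is not surjective for the trivial
representation.
\end{proposition}

\begin{proof}
Let $U=\mathrm{SU}(2)\times\mathrm{SU}(2)$ and
$G=\{(g,(g^*)^{-1});\ g\in\mathrm{SL}_2(\C)\}$. With
$H:=\operatorname{diag}(1,-1)$ we normalize $(H,-H)\in\fp$ to have
length $1$. Then $|\rho|=2$. Let $Y:=\PP^1\times\PP^1$, let
$p\colon Z\to Y$ be the bundle of lines in
$\cO(-2,-1)\oplus\cO(-4,-4)$, and let $L$ be the dual of the
tautological bundle. It is very ample, and we give it the Fubini--Study
metric. The unit vectors of $L^{-1}$ are
\[
\hat z=(\zeta_0\,v^2\otimes w,\ \zeta_1\,v^4\otimes w^4),\qquad
v,w\in\C^2,\quad |v|=|w|=|\zeta_0|^2+|\zeta_1|^2=1 .
\]
Let $n_v\in\fp$ be the unit vector which represents
$(\xi,-\xi)\mapsto\langle\xi v,v\rangle$. Then
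\[
\mu_\fp(z)=(2+2|\zeta_1|^2)\,n_v-(1+3|\zeta_1|^2)\,n_w .
\]
So $\cM_\fp$ is given by $\zeta_0=0$ and $[v]=[w]$. The closed
$G$-stable sets $\{\zeta_1=0\}$ and $\{v\perp w\}$ do not meet
$\cM_\fp$. Every other orbit contains a point with $v=w=(1,0)$, and
$\exp t(H,-H)$ drives this point into $\cM_\fp$ for $t\to-\infty$.
Hence the two sets form the complement of $\Zss$, and $\gamma=1$.

We regard $\zeta_0$ and $\zeta_1$ as invariant sections of
$L\otimes p^*\cO(-2,-1)$ and $L\otimes p^*\cO(-4,-4)$. Then
$s:=\zeta_0^2/\zeta_1$ is an invariant holomorphic section of
$L\otimes p^*\cO(0,2)$ on $\Zss$. On $Y$ we have $H^0(Y,\cO(0,-2))=0$,
and $H^1(Y,\cO(0,-2))$ is the trivial module $\C$. Its generator
therefore lifts to a class $\kappa\in H^1_G(Y,\cO(0,-2))$. We get a
class $s\cdot p^*\kappa\in H^1_G(\Zss,L)$.

Its image in $H^1(\Zss,L)$ is not zero. To see this, restrict it to the
part of $\Zss$ over the diagonal $\PP^1\subset Y$. This part is the
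total space of $\cO(5)$ with fiber coordinate $\zeta_0/\zeta_1$.
Multiplication by $s$ embeds $\cO(-2)$ into the direct image of $L$ on
$\PP^1$, and the second Taylor coefficient along the fibers splits this
embedding. The restriction of $\kappa$ generates
$H^1(\PP^1,\cO(-2))$, and the Leray edge map is injective in degree
$1$.

On the other hand $H^1(Z,L)=H^1(Y,\cO(2,1)\oplus\cO(4,4))=0$. Thus
$s\cdot p^*\kappa$ is not the restriction of a class in $H^1_G(Z,L)$.
\end{proof}

\begin{thebibliography}{HSch07}

\bibitem[Bi71]{Bi71}
D.~Birkes, \emph{Orbits of linear algebraic groups}, Ann. of Math.
\textbf{93} (1971), 459--475.

\bibitem[BMZ17]{BMZ17}
J.-M. Bismut, X.~Ma, and W.~Zhang, \emph{Asymptotic torsion and
Toeplitz operators}, J. Inst. Math. Jussieu \textbf{16} (2017),
223--349.

\bibitem[Bo85]{Bo85}
A.~Borel, \emph{The $L^2$-cohomology of negatively curved Riemannian
symmetric spaces}, Ann. Acad. Sci. Fenn. Ser. A I Math. \textbf{10}
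(1985), 95--105.

\bibitem[BW00]{BW00}
A.~Borel and N.~Wallach, \emph{Continuous cohomology, discrete
subgroups, and representations of reductive groups}, second ed., Amer.
Math. Soc., 2000.

\bibitem[Br01]{Br01}
M.~Braverman, \emph{Cohomology of the Mumford quotient}, Quantization
of singular symplectic quotients, Progr. Math. \textbf{198},
Birkh\"auser, 2001, 47--59.

\bibitem[BL92]{BL92}
J.~Br\"uning and M.~Lesch, \emph{Hilbert complexes}, J. Funct. Anal.
\textbf{108} (1992), 88--132.

\bibitem[CHH88]{CHH88}
M.~Cowling, U.~Haagerup, and R.~Howe, \emph{Almost $L^2$ matrix
coefficients}, J. Reine Angew. Math. \textbf{387} (1988), 97--110.

\bibitem[DS20]{DS20}
D.~Dumas and A.~Sanders, \emph{Geometry of compact complex manifolds
associated to generalized quasi-Fuchsian representations}, Geom. Topol.
\textbf{24} (2020), 1615--1693.

\bibitem[GV88]{GV88}
R.~Gangolli and V.~S. Varadarajan, \emph{Harmonic analysis of spherical
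functions on real reductive groups}, Springer, 1988.

\bibitem[Gr03]{Gr03}
M.~Gromov, \emph{On the entropy of holomorphic maps}, Enseign. Math.
\textbf{49} (2003), 217--235.

\bibitem[GS82]{GS82}
V.~Guillemin and S.~Sternberg, \emph{Geometric quantization and
multiplicities of group representations}, Invent. Math. \textbf{67}
(1982), 515--538.

\bibitem[HL01]{HL01}
F.~R. Harvey and H.~B. Lawson, \emph{Finite volume flows and Morse
theory}, Ann. of Math. \textbf{153} (2001), 1--25.

\bibitem[HSch07]{HSch07}
P.~Heinzner and G.~W. Schwarz, \emph{Cartan decomposition of the moment
map}, Math. Ann. \textbf{337} (2007), 197--232.

\bibitem[HSt07]{HSt07}
P.~Heinzner and H.~St\"otzel, \emph{Semistable points with respect to
real forms}, Math. Ann. \textbf{338} (2007), 1--9.

\bibitem[Ho09]{Ho09}
P.~Hochs, \emph{Quantisation commutes with reduction at discrete series
representations of semisimple groups}, Adv. Math. \textbf{222} (2009),
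862--919.

\bibitem[Ka93]{Ka93}
J.~Kalkman, \emph{BRST model for equivariant cohomology and
representatives for the equivariant Thom class}, Comm. Math. Phys.
\textbf{153} (1993), 447--463.

\bibitem[KLM09]{KLM09}
M.~Kapovich, B.~Leeb, and J.~Millson, \emph{Convex functions on
symmetric spaces, side lengths of polygons and the stability
inequalities for weighted configurations at infinity}, J. Differential
Geom. \textbf{81} (2009), 297--354.

\bibitem[Ne59]{Ne59}
E.~Nelson, \emph{Analytic vectors}, Ann. of Math. \textbf{70} (1959),
572--615.

\bibitem[Pa15]{Pa15}
P.-E. Paradan, \emph{Quantization commutes with reduction in the
non-compact setting: the case of holomorphic discrete series}, J. Eur.
Math. Soc. \textbf{17} (2015), 955--990.

\bibitem[Sch76]{Sch76}
W.~Schmid, \emph{$L^2$-cohomology and the discrete series}, Ann. of
Math. \textbf{103} (1976), 375--394.

\bibitem[Su09]{Su09}
B.~Sun, \emph{Bounding matrix coefficients for smooth vectors of
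tempered representations}, Proc. Amer. Math. Soc. \textbf{137} (2009),
353--357.

\bibitem[Te00]{Te00}
C.~Teleman, \emph{The quantization conjecture revisited}, Ann. of Math.
\textbf{152} (2000), 1--43.

\bibitem[Wo69]{Wo69}
J.~A. Wolf, \emph{The action of a real semisimple group on a complex
flag manifold. I}, Bull. Amer. Math. Soc. \textbf{75} (1969),
1121--1237.

\bibitem[Zh99]{Zh99}
W.~Zhang, \emph{Holomorphic quantization formula in singular
reduction}, Commun. Contemp. Math. \textbf{1} (1999), 281--293.

\end{thebibliography}

\end{document}
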